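# Beyond the exponent 3/4 in the parity problem for the partition function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $X$, the partition function $p(n)$ is odd for at least $X^{0.7807}$ integers $n\le X$, and even for at least $X^{0.7807}$ of them. The best previous exponent was $3/4$. Along an unbounded sequence of $X$ we reach the exponent $4/5$ for both parities, and $0.809$ for odd values. The proof uses Monsky's embedding of the kernel of $T_3$, on level one modular forms mod 2, into the space spanned by the powers of $\eta(24z)$.

## 1. Introduction

For $i\in\{0,1\}$ put
$$N_i(X)=\#\{0\le n\le X:\ p(n)\equiv i \pmod 2\}.$$
Parkin and Shanks [PS] conjectured that $N_0(X)\sim N_1(X)\sim X/2$.

For a long time the known lower bounds stayed near $\sqrt X$.

- Nicolas, Ruzsa and Sárközy [NRS] proved $N_0(X)\gg X^{1/2}$ and $N_1(X)\gg_\varepsilon X^{1/2-\varepsilon}$.
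- Bellaïche and Nicolas [BN] proved $N_0(X)\gg X^{1/2}\log\log X$.
- Bellaïche, Green and Soundararajan [BGS] proved $N_1(X)\gg X^{1/2}/\log\log X$.
- Zheng, building on work of Ono and Swaminathan, proved $N_1(X)\gg X^{1/2}$ (see [W, §1]).

The best previous result is that of L. Wang [W], from November 2026:
$$\min\{N_0(X),N_1(X)\}\gg \frac{X^{3/4}}{\log X\,\log\log X}.$$
We improve it by a power of $X$, for both parities.

**Theorem 1.** *Let $\kappa=(\sqrt{17}-1)/4=0.78077\ldots$. For every $\varepsilon>0$ and all sufficiently large $X$,*
$$\min\{N_0(X),N_1(X)\}\ge X^{\kappa-\varepsilon}.$$

**Theorem 2.** *We have*
$$\limsup_{X\to\infty}\frac{\log\min\{N_0(X),N_1(X)\}}{\log X}\ge\frac45,
\qquad
\limsup_{X\to\infty}\frac{\log N_1(X)}{\log X}\ge\frac{1+\sqrt5}{4}=0.80901\ldots.$$

These theorems do not give positive density, and the Parkin–Shanks conjecture remains open.

### The method and its sources

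Let $D$ be the reduction of $\eta(24z)$ mod 2. To determine the mod 2 Hecke algebra of level 3, Monsky [M, Lemma 2.11] shows that the kernel of $T_3$ on odd level one forms embeds in the span of the powers of $D$. We use this embedding for a different purpose, since $1/D$ is the generating function of $p(n)$ mod 2.

By Nicolas and Serre [NS, §9], the kernel of $T_3$ is spanned by binary theta series. For each power of two $f$, the embedding turns these into $f$ polynomials in $D$ of degree at most $S=4f^2$. Their expansions are sparse and have almost disjoint supports. Dividing them by $D^S=D(q^S)$ gives $f$ congruences for each large prime (Proposition 3).

These congruences relate partition values at two very different scales. If there are not too many odd values at the small scale, we show that they rarely cancel. Each of them then forces many values of both parities at the large scale. Feeding this estimate back into itself gives $\kappa$.

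As in [W], we use Faber polynomials, read off coefficients at primes, and detect even values from the parity of the number of terms in a congruence. The congruences of [W] come from the fixed unary theta series $D^4$ and $D^{16}$. The growing family of binary theta series, the non-cancellation estimate and the recursion are new here. No result of [W] is needed in the proofs.

## 2. A family of congruences

Power series have coefficients in $\mathbb F_2$ unless stated otherwise. Put
$$F=\sum_{x>0\text{ odd}}q^{x^2},\qquad G=F(q^3),\qquad D=F+F(q^9)=\sum_{x>0,\ (x,6)=1}q^{x^2}.$$
By the identities of Euler and Jacobi, $F$ is the reduction of $\Delta$, $D$ is the reduction of $\eta(24z)$, and $G=D^3$. The modular equation of level 3 reduces to
$$(F+G)^4=FG \tag{1}$$
(see [M, Theorem 2.2]). Write
$$P=1/D=\sum_{k\ge-1}c(k)q^k.$$
Then $c(24n-1)\equiv p(n)\pmod 2$, and $c(k)=0$ unless $k\equiv-1\pmod{24}$. Put
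$$\mathcal K=\{k:c(k)=1\},\qquad K(Z)=\#\{k\in\mathcal K:k\le Z\}=N_1\big((Z+1)/24\big).$$

The first lemma is the classical replicability of $j^{1/3}$, reduced mod 2.

**Lemma 1.** *Let $m\ge1$ be prime to $6$. There is a polynomial $P_m$ in $P$ such that $P_m=q^{-m}+O(q)$ and, for every $n\ge1$ prime to $m$, the coefficient of $q^n$ in $P_m$ is $c(mn)$.*

*Proof.* Work over $\mathbb C$, and let $\gamma=E_4/\eta^8$. Then $\gamma(3z)=\sum b(k)q^k$ has integer coefficients, supported on $k\equiv-1\pmod 3$. We have $b(k)\equiv c(k)\pmod2$, because $E_4\equiv1$ and $\eta(3z)^8\equiv\eta(24z)$.

We have $\gamma(gz)=\nu(g)\gamma(z)$ for a cubic character $\nu$ of $SL_2(\mathbb Z)$ that factors through $SL_2(\mathbb Z/3)$. Define
$$\gamma_m(z)=\sum_{ad=m}\ \sum_{t\bmod d}\gamma\Big(\frac{az+3t}{d}\Big).$$
The matrices $\begin{pmatrix}a&3t\\0&d\end{pmatrix}$ represent the left $SL_2(\mathbb Z)$-orbits of integer matrices of determinant $m$. They are all congruent to $\pm\,\mathrm{diag}(1,m)$ mod 3, and conjugation by $\mathrm{diag}(1,m)$ takes $\nu$ to $\nu^m$. Hence $\gamma_m(gz)=\nu(g)^m\gamma_m(z)$. Moreover
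$$\gamma_m(3z)=\sum_{ad=m}d\sum_k b(dk)q^{ak}=q^{-m}+O(q).$$

Subtract from $\gamma_m$ an integer combination of the powers $\gamma^j$, with $0<j\le m$ and $j\equiv m\pmod 3$, so as to remove the principal part. The cube of the remainder is holomorphic, invariant under $SL_2(\mathbb Z)$ and zero at the cusp, so it vanishes. Thus $\gamma_m\in\mathbb Z[\gamma]$. Take $P_m$ to be $\gamma_m(3z)$ mod 2. ∎

From now on $f\ge4$ is a power of two and
$$S=4f^2.$$
Thus $S\equiv1\pmod3$ and $8\mid S$.

Consider the Gaussian integers $\alpha=x+2iy$ with $x>0$ odd and $y\in\mathbb Z$. They generate each ideal of odd norm exactly once. Call $y/x\bmod f$ the *class* of $\alpha$. For $s\in\mathbb Z/f$ let
$$\theta_s=\sum_{\alpha\text{ of class }s}q^{|\alpha|^2}.$$
Let $\Omega$ be the set of these $\alpha$ for which $|\alpha|^2\equiv2\pmod 3$. Let $\Omega_s$ be its subset of class $s$, and put
$$\varphi_s=\sum_{\alpha\in\Omega_s}q^{|\alpha|^2}.$$

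**Lemma 2.** *The series $\varphi_s$ is a polynomial in $D$ of degree at most $S$.*

*Proof.* **Step 1: $\theta_s$ is a polynomial in $F$ of degree at most $f^2+1$.** This follows from a formula stated in [NS, §9], whose proof we include.

The classes mod $f$ form the group
$$C_f=\{\alpha\in(\mathbb Z[i]/2f)^\times:\alpha\equiv1 \bmod 2\}\big/(\mathbb Z/2f)^\times,$$
on which complex conjugation acts by inversion. Let $\Theta_\tau$, for $\tau\in C_{2f}$, be the corresponding theta series for the modulus $2f$. Then $\Theta_\tau=\Theta_{\tau^{-1}}$. If the odd prime $\ell$ is the norm of an ideal of class $\sigma$, unique factorization of ideals gives
$$T_\ell\Theta_\tau=\Theta_{\tau\sigma}+\Theta_{\tau\sigma^{-1}}.$$

Let $\iota\in C_{2f}$ be the class of $1+if$. Its members have $y=(f/2)y'$ with $y'\equiv x\pmod 4$, so
$$\Theta_\iota=F(q)F(q^{f^2})=F^{f^2+1}.$$
Also $\iota^2$ is the nontrivial element of the kernel of $C_{2f}\to C_f$. Therefore
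$$T_\ell F^{f^2+1}=\Theta_{\iota\sigma}+\Theta_{\iota^{-1}\sigma}=\theta_s,$$
where $s$ is the image of $\iota\sigma$. Every class $\sigma$ contains a prime ideal of degree one, so every $s$ occurs.

Finally, $T_\ell$ does not raise the degree in $F$. Indeed, the polynomials in $F$ of degree at most $d$ are exactly the reductions of the integral level one forms of weight $12d$. So $\theta_s=h(F)$ with $\deg h\le f^2+1$.

**Step 2: Monsky's embedding.** We have $3\mid x^2+4y^2$ only if $3\mid x$ and $3\mid y$, and multiplication by $3$ preserves classes. So the terms of $\theta_s$ with exponent divisible by $3$ sum to $\theta_s(q^9)$. Equivalently, $T_3\theta_s=0$. The remaining terms sum to
$$\psi=h(F)+h(F+D).$$
Monsky's lemma says that $\psi\in\mathbb F_2[D]$. Here is a direct proof.

By (1) and $G=D^3$, the roots of $Y^4+D^3Y+D^{12}$ in $\mathbb F_4((q))$ are $F+\omega D$ with $\omega\in\mathbb F_4$. These roots are $F(q^9)$ and the three series $F(\zeta q)$ with $\zeta^3=1$. Hence
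$$\sum_{\omega\in\mathbb F_4}h(F+\omega D)=\theta_s(q^9)+\sum_{\zeta^3=1}\theta_s(\zeta q)=0.$$
The Galois group of $\mathbb F_4(D,F)/\mathbb F_4(D)$ acts by translations $F\mapsto F+\omega D$, and the last identity shows that it fixes $\psi$. Since $\psi$ is integral over $\mathbb F_4[D]$ and its $q$-coefficients lie in $\mathbb F_2$, we get $\psi\in\mathbb F_2[D]$.

**Step 3: the degree.** Extend the valuation $-\deg_D$ to $\mathbb F_4(D,F)$. A root of $Y^4+D^3Y+D^{12}$ has degree at most $3$, since otherwise $Y^4$ would dominate the other terms. So $\deg_D\psi\le3(f^2+1)\le S$.

All exponents in $D^j$ are congruent to $j$ mod 3. Thus $\varphi_s$ is the sum of those monomials $D^j$ in $\psi$ with $j\equiv2\pmod3$. ∎

Define the integer
$$R_s(n)=\#\{(k,\alpha)\in\mathcal K\times\Omega_s:\ kS+|\alpha|^2=n\}.$$
For $\alpha\in\Omega_s$ we have $|\alpha|^2\equiv1+4s\pmod 8$. So $R_s(n)\neq0$ implies $n\equiv1+12s\pmod{24}$.

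**Proposition 3.** *Let $s\in\mathbb Z/f$, and let $\ell>S$ be a prime with $\ell\equiv1+12s\pmod{24}$. Then*
$$\sum_{\alpha\in\Omega_s,\ |\alpha|^2<S}p\left(\frac{(S-|\alpha|^2)\ell+1}{24}\right)\equiv R_s(\ell)\pmod 2, \tag{2}$$
*and all the arguments of $p$ are positive integers.*

*Proof.* By Lemma 2, $\varphi_sP^S$ is a polynomial in $P$. Since $S$ is a power of two,
$$P^S=P(q^S)=q^{-S}+O(q^{23S}).$$
So $\varphi_sP^S=\sum_nR_s(n)q^n$. Its terms of non-positive exponent sum to $\sum q^{-m}$, where $m=S-|\alpha|^2$ and $\alpha$ runs over the range of summation in (2).

Each such $m$ satisfies $m\equiv-1-4s\pmod8$ and $m\equiv2\pmod 3$. Thus $(m,6)=1$ and $m\ell\equiv-1\pmod{24}$. A polynomial in $P$ that is $O(q)$ must vanish, so
$$\varphi_sP^S=\sum_{\alpha\in\Omega_s,\ |\alpha|^2<S}P_{S-|\alpha|^2}.$$
Now compare coefficients of $q^\ell$, using Lemma 1. ∎

**Example.** The condition $\ell>S$ was used only to ensure that $\ell$ divides no $m$. For $f=4$ and $s=1$, the values of $m$ are $11,35,59$. Taking $\ell=37$, we have $R_1(37)=1$, from $37=-64+|1+10i|^2$. Indeed,
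$$p(17)+p(54)+p(91)=297+386155+64112359$$
is odd.

## 3. Two counting lemmas

We want many pairs $(s,\ell)$ with $R_s(\ell)=1$. The first lemma bounds repeated representations within a class.

**Lemma 4.** *Let $2\le L\le f^2$, and let $h$ be an integer with $|h|\le L^2$. Consider the $\alpha\in\Omega$ with $|\alpha|^2\le SL$ for which some $\alpha'\in\Omega$ of the same class satisfies*
$$\alpha'\ne\alpha,\qquad |\alpha'|^2=|\alpha|^2+hS.$$
*Their number is $O(fL\log L)$, with an absolute implied constant.*

*Proof.* Let $\Lambda=\mathbb Z+2i\mathbb Z$. Equality of classes gives $\alpha'\equiv\lambda\alpha\pmod{f\Lambda}$ for some odd integer $\lambda$. The two norms are odd and congruent mod $f$, so $\lambda^2\equiv1\pmod f$. Hence $\lambda\equiv\pm1\pmod{f/2}$, and
$$\pm\alpha'=\alpha+\tfrac f2\beta,\qquad\beta\in\Lambda.$$
Here $\beta\ne0$, since $\alpha$ and $\alpha'$ are distinct and have positive real parts. Taking norms gives
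$$\operatorname{Re}(\alpha\bar\beta)=\tfrac f4\big(16h-|\beta|^2\big). \tag{3}$$

Since $|\alpha|\le2f\sqrt L$, we get $\big|16h-|\beta|^2\big|\le8\sqrt L\,|\beta|$. Thus $|\beta|$ lies in the interval $I$ of length $16\sqrt L$ centred at $4\sqrt{\max(h,0)}$. In particular $|\beta|\le12L$.

Write $\beta=e\beta_0$, with $e\ge1$ and $\beta_0$ primitive in $\Lambda$. For fixed $\beta$, equation (3) confines $\alpha$ to a line on which points of $\Lambda$ are spaced $\gg|\beta_0|$ apart. So the number of possible $\alpha$ is
$$\ll 1+f\sqrt L/|\beta_0|. \tag{4}$$

To sum (4) over $\beta$, we use the following fact. For any interval $I'$ of length $w$, the sum of $1/|\xi|$ over nonzero $\xi\in\Lambda$ with $|\xi|\in I'$ is $O(w+1)$. This holds because each annulus $j<|\xi|\le j+1$ contains $O(j+1)$ points of $\Lambda$.

It follows that the number of $\beta$ is $O(L^{3/2})$, which is $O(fL)$. It also follows that the $\beta$ with $e\le\sqrt L$ contribute
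$$\ll\sum_{e\le\sqrt L}(\sqrt L/e+1)\ll\sqrt L\log L$$
to $\sum_\beta1/|\beta_0|$. If $e>\sqrt L$, then $|\beta_0|\le12\sqrt L$, and each such $\beta_0$ allows $O(\sqrt L/|\beta_0|)$ values of $e$. These $\beta$ contribute
$$\ll\sqrt L\sum_{0<|\beta_0|\le12\sqrt L}|\beta_0|^{-2}\ll\sqrt L\log L.$$
Summing (4) now proves the lemma. ∎

The second lemma produces primes of the form $A+|\alpha|^2$. The shift $A$ may be much larger than $|\alpha|^2$, and it ranges over a set with no known structure. The average over $A$ is what lets the large sieve handle the large moduli.

For the small moduli we use the following weak form of the Bombieri–Vinogradov theorem in short intervals [PPS]. For every $B>0$, uniformly for $x^{3/4}\le H\le x$,
$$\sum_{t\le x^{1/40}}\ \max_{(a,t)=1}\ \Bigg|\sum_{\substack{x<\ell\le x+H,\ \ell\text{ prime}\\ \ell\equiv a\ (t)}}\log\ell-\frac H{\phi(t)}\Bigg|\ll_B\frac H{(\log x)^B}. \tag{5}$$

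**Lemma 5.** *Let $\varepsilon>0$, let $M$ be large in terms of $\varepsilon$, and let $M\le Y\le M^{5/4}$. Let $\mathcal A\subset[1,Y]$ be a set of integers congruent to $8$ mod $12$, with $|\mathcal A|\ge YM^{-9/10}$. Then there are at least $|\mathcal A|M^{1-\varepsilon}$ pairs $(A,\alpha)\in\mathcal A\times\Omega$ such that $|\alpha|^2\le M$ and $A+|\alpha|^2$ is prime.*

*Proof.* We may assume $\varepsilon<1/1000$. Put
$$\eta=\varepsilon/2,\qquad H=M^{1-\eta},\qquad Q=M^{1/50},\qquad U=\sqrt{M/2}.$$
Cover $[1,Y]$ by at most $2Y/H$ disjoint intervals $(A_0-H,A_0]$. The intervals containing fewer than $Q$ elements of $\mathcal A$ account for at most half of $\mathcal A$. Fix one of the other intervals, and let $\mathcal B$ be its intersection with $\mathcal A$. It suffices to find $\gg|\mathcal B|H/(\log M)^2$ pairs with $A\in\mathcal B$.

Put $x=A_0+M/2$. Let $\lambda(n)=\log n$ if $n\in(x,x+H]$ is a prime congruent to $1$ mod 12, and let $\lambda(n)=0$ otherwise. If $\lambda(n)\ne0$ and $A\in\mathcal B$, then $m=n-A$ satisfies
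$$m\equiv5\pmod{12},\qquad M/2<m<M/2+2H\le M.$$
Let $\chi$ be the nontrivial character mod 4. For such $m$, the number of $\alpha\in\Omega$ with $|\alpha|^2=m$ is
$$\rho(m)=\sum_{d\mid m}\chi(d)=2\sum_{d\mid m,\ d<\sqrt m}\chi(d).$$
So it suffices to prove
$$\sum_{A\in\mathcal B}\sum_n\lambda(n)\rho(n-A)\gg|\mathcal B|H/\log M. \tag{6}$$

There are $O(H/U)$ integers $d$ with $U<d<\sqrt{M/2+2H}$. For fixed $A$, each of them divides $O(H/U)$ of the numbers $n-A$. These divisors contribute $O(|\mathcal B|HM^{-\eta}\log M)$ to (6), which is negligible.

For the other divisors we use the Ramanujan sums $C_t(m)=\sum^*_{a\bmod t}e^{2\pi iam/t}$, where the star restricts to $(a,t)=1$. Since $1_{d\mid m}=d^{-1}\sum_{t\mid d}C_t(m)$, we have
$$\sum_{d\mid m,\ d\le U}\chi(d)=\sum_{t\le U}w(t)C_t(m),$$
where
$$w(t)=\sum_{d\le U,\ t\mid d}\frac{\chi(d)}d=\frac\pi4\,\frac{\chi(t)}t+O\Big(\frac1U\Big).$$
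Also $|w(t)|\le1/t$, and $w(t)=0$ for even $t$.

*The range $Q<t\le U$.* By the large sieve inequality,
$$\sum_{t\le U}\ \sideset{}{^*}\sum_{a\bmod t}\Big|\sum_n\lambda(n)e^{2\pi ian/t}\Big|^2\ll MH(\log M)^2.$$
Next, $|C_t(h)|\le(t,h)$, and $\sum_{t>Q}(t,h)/t^2\ll\tau(|h|)/Q$ for $h\neq0$, where $\tau$ is the divisor function. As $|\mathcal B|\ge Q$, it follows that
$$\sum_{Q<t\le U}\frac1{t^2}\sideset{}{^*}\sum_{a\bmod t}\Big|\sum_{A\in\mathcal B}e^{-2\pi iaA/t}\Big|^2
=\sum_{A,A'\in\mathcal B}\ \sum_{Q<t\le U}\frac{C_t(A-A')}{t^2}
\ll\frac{|\mathcal B|^2M^\eta}{Q}.$$
By the Cauchy–Schwarz inequality, this range contributes $O(|\mathcal B|HM^{\eta}Q^{-1/2}\log M)$ to (6). This is again negligible.

*The range $t\le Q$.* Fix $A\in\mathcal B$. For odd $t$,
$$\sum_n\lambda(n)C_t(n-A)=\sum_{d\mid t}d\,\mu(t/d)\sum_{n\equiv A\ (d)}\lambda(n).$$
The inner sum vanishes if $3\mid d$, because $n\equiv1$ and $A\equiv2\pmod3$. It also vanishes if $(d,A)>1$. Otherwise it runs over one reduced class mod $12d$, with expected value $H/(4\phi(d))$.

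We have $x^{3/4}\le H\le x$ and $12Q\le x^{1/40}$, so (5) applies. Since $\sum_{t\le Q,\ d\mid t}d\,|w(t)|\ll\log M$, we obtain
$$\sum_{t\le Q}w(t)\sum_n\lambda(n)C_t(n-A)=\frac H4\sum_{t\le Q}w(t)g(t)+O\Big(\frac H{(\log M)^{2}}\Big),$$
where
$$g(t)=\sum_{d\mid t,\ (d,3A)=1}\frac{d\,\mu(t/d)}{\phi(d)}.$$
The function $g$ is multiplicative and supported on squarefree integers. At a prime $\ell$ it equals $-1$ if $\ell\mid3A$, and $1/(\ell-1)$ otherwise. In particular $|g(t)|\le\min\{1,(t,3A)/\phi(t)\}$. Completing the sum gives
$$\sum_{t\le Q}w(t)g(t)=\frac\pi4\prod_{\ell\mid3A}\Big(1-\frac{\chi(\ell)}\ell\Big)\prod_{\ell\nmid3A}\Big(1+\frac{\chi(\ell)}{\ell(\ell-1)}\Big)+O\Big(\frac{M^\eta}Q+\frac QU\Big).$$
The main term is $\gg\phi(3A)/(3A)\gg1/\log M$. Summing over $A\in\mathcal B$ proves (6). ∎

## 4. From one scale to the next

**Proposition 6.** *Fix $0<\delta\le1/20$, and let $f$ be a power of two that is large in terms of $\delta$. Suppose that positive reals $L$ and $Z$ satisfy*
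$$L\le Z\le\min(L,f)^{3/2},\qquad K(Z)\le f^{1-\delta},\qquad K(Z-L)\ge(Z/L)f^{2/5}.$$
*Then, for both $i=0$ and $i=1$,*
$$N_i(16f^4Z)\ge f^{2-\delta}L\,K(Z-L).$$

*Proof.* Put $J=K(Z-L)$. The hypotheses force $J$, $Z$ and $L$ to tend to infinity with $f$.

**Step 1: many representations of primes.** Apply Lemma 5 with
$$M=SL,\qquad Y=SZ,\qquad\varepsilon=\delta/8,\qquad\mathcal A=\{kS:k\in\mathcal K,\ 1\le k\le Z-L\}.$$
The elements of $\mathcal A$ are congruent to $8$ mod 12. We have $Y/M=Z/L\le Z^{1/3}\le f^{1/2}\le M^{1/4}$. Since $M\le4f^{7/2}$, we also have $|\mathcal A|=J-1\ge(Y/M)M^{1/10}$. So the lemma applies.

It gives at least $2JLf^{2-\delta/2}$ pairs $(k,\alpha)\in\mathcal K\times\Omega$ with
$$1\le k\le Z-L,\qquad|\alpha|^2\le SL,\qquad \ell=kS+|\alpha|^2\text{ prime}.$$
All these primes lie in $(S,SZ]$.

**Step 2: most representations are unique in their class.** Call such a pair *bad* if $R_s(\ell)>1$, where $s$ is the class of $\alpha$. For a bad pair there are $k'\in\mathcal K$ with $k'\le Z$, and $\alpha'\in\Omega_s$ with $\alpha'\ne\alpha$, such that
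$$|\alpha'|^2=|\alpha|^2+(k-k')S.$$
Here $|k-k'|\le Z+1\le L^2$. Applying Lemma 4 for each $k$ and $k'$, we see that the number of bad pairs is
$$\ll J\,K(Z)\,fL\log L\ll JLf^{2-\delta}\log f.$$

Let $\mathcal P_s$ be the set of primes $\ell\in(S,SZ]$ with $\ell\equiv1+12s\pmod{24}$. Put
$$u_s=\#\{\ell\in\mathcal P_s:R_s(\ell)=1\},\qquad v_s=\#\{\ell\in\mathcal P_s:R_s(\ell)=0\}.$$
Distinct pairs $(k,\alpha)$ that are not bad give distinct pairs $(s,\ell)$. Therefore
$$\sum_su_s\ge JLf^{2-\delta/2}. \tag{7}$$

**Step 3: $v_s\ge u_s$ for every $s$.** There are $O(fZ)$ elements $\alpha=x+2iy$ of $\Omega_s$ with $|\alpha|^2\le S(Z+1)$. Indeed, there are $O(f\sqrt Z)$ choices of $x$, and then $O(\sqrt Z)$ choices of $y\equiv sx\pmod f$.

So $R_s(n)\ne0$ for at most $O(K(Z)fZ)=O(f^{2-\delta}Z)$ integers $n\le SZ$. On the other hand $|\mathcal P_s|\gg f^2Z/\log f$, by the prime number theorem for progressions mod 24. Hence $v_s\ge|\mathcal P_s|/2\ge u_s$.

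**Step 4: partition values.** Fix $s$ and consider (2). The number of terms on its left side does not depend on $\ell$.

- If $R_s(\ell)=1$, some term is odd.
- If the number of terms is even and $R_s(\ell)=1$, some term is even.
- If the number of terms is odd and $R_s(\ell)=0$, some term is even.

By Step 3, for each parity $i$ there are at least $u_s$ primes $\ell\in\mathcal P_s$ for which some term has parity $i$. The sets $\Omega_s$ are disjoint. So we obtain at least $\sum_su_s$ distinct pairs $(\alpha,\ell)$ for which
$$n=\frac{(S-|\alpha|^2)\ell+1}{24}$$
satisfies $p(n)\equiv i\pmod 2$ and $n\le S^2Z=16f^4Z$.

The integer $n$ determines $\ell$, which is the only prime factor of $24n-1$ exceeding $S$. So $n$ determines $|\alpha|^2$. This leaves at most $\tau(|\alpha|^2)\le f^{\delta/2}$ possibilities for $\alpha$. The proposition now follows from (7). ∎

## 5. Proofs of the theorems

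### Proof of Theorem 1

Put
$$a_i=\liminf_{X\to\infty}\frac{\log N_i(X)}{\log X}.$$
By [NRS], $a_1\ge1/2$. Fix $b$ with $0.45\le b<a_1$, so that $K(Z)\ge Z^b$ for all large $Z$. Fix $0<\delta\le1/20$. For a large power of two $f$, put
$$Z_1=f^{2/(1+b)}\le f^{1.38}.$$
We claim that
$$N_i(16f^4Z_1)\gg f^{4-3\delta}\qquad(i=0,1). \tag{8}$$

*Case 1: $K(Z_1)\le f^{1-\delta}$.* Take $Z=Z_1$ and $L=Z_1/2$. Then $K(Z-L)\gg Z_1^b\ge f^{0.6}$, so Proposition 6 applies. It gives
$$N_i(16f^4Z_1)\gg f^{2-\delta}Z_1^{1+b}=f^{4-\delta}.$$

*Case 2: $K(Z_1)>f^{1-\delta}$.* Put $L=\lfloor f^{1-\delta}/2\rfloor$, and let $Z$ be the $2L$-th smallest element of $\mathcal K$. Then $L\le Z\le Z_1$ and $K(Z)=2L\le f^{1-\delta}$. The interval $(Z-L,Z]$ contains only $L$ integers, so $K(Z-L)\ge L$.

Since $L\gg f^{0.95}$ and $Z\le f^{1.38}$, we have $Z\le L^{3/2}$ and $(Z/L)f^{2/5}\ll f^{0.83}$. So Proposition 6 applies again, and gives
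$$N_i(16f^4Z_1)\ge N_i(16f^4Z)\ge f^{2-\delta}L^2\gg f^{4-3\delta}.$$

This proves (8). Given a large $X$, choose the largest power of two $f$ with $16f^{4+2/(1+b)}\le X$. Then (8) yields
$$a_i\ge\frac{4-3\delta}{4+2/(1+b)}.$$
Letting $\delta\to0$ and $b\to a_1$, we obtain
$$a_i\ge\frac{2+2a_1}{3+2a_1}\qquad(i=0,1). \tag{9}$$

For $i=1$ this says $2a_1^2+a_1-2\ge0$, so $a_1\ge\kappa$. The right side of (9) is increasing in $a_1$ and equals $\kappa$ at $a_1=\kappa$. Hence $a_0\ge\kappa$ as well. ∎

### Proof of Theorem 2

Let $\bar a=\limsup_{X\to\infty}\log N_1(X)/\log X$, so that $\kappa\le\bar a\le1$. Fix $0<\delta\le1/20$.

Since $1\le K(Z)\ll Z$, there are infinitely many powers of two $Z$ with $K(Z)\le4K(Z/2)$. For a large such $Z$, let $f$ be the least power of two with $K(Z)\le f^{1-\delta}$. Then $K(Z/2)\ge f^{1-\delta}/8$. By Theorem 1, $Z\le K(Z)^{4/3}\le f^{4/3}$.

So Proposition 6 applies with $L=Z/2$. For $X=16f^4Z$ it gives
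$$\min\{N_0(X),N_1(X)\}\gg f^{3-2\delta}Z\gg X/f^{1+2\delta}.$$
Moreover $f^{1-\delta}\le2K(Z)\le Z^{\bar a+\delta}$, so $X\ge f^{4+(1-\delta)/(\bar a+\delta)}$. Letting $Z\to\infty$ and then $\delta\to0$, we get
$$\limsup_{X\to\infty}\frac{\log\min\{N_0(X),N_1(X)\}}{\log X}\ge1-\frac1{4+1/\bar a}=\frac{3\bar a+1}{4\bar a+1}.$$

The right side is at least $4/5$, because $\bar a\le1$. The left side is at most $\bar a$, so $4\bar a^2-2\bar a-1\ge0$. Therefore $\bar a\ge(1+\sqrt5)/4$. ∎
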